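\documentclass[11pt]{article}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\intr}{\operatorname{int}}

\begin{document}

\begin{center}
\huge{Local connectivity of symplectomorphism groups of Weinstein four-manifolds with application to symplectic homeomorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1cm}

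\begin{abstract}
We prove that the group of compactly supported Hamiltonian diffeomorphisms of every four-dimensional Weinstein domain is locally path connected in the $C^0$-topology. More generally, every $C^0$-small compact family of symplectomorphisms can be contracted through $C^0$-small families. Local path connectedness was known for closed surfaces and for balls. The proof combines an extension lemma, which comes from Gromov's theory of pseudo-holomorphic curves, with Kirby's torus trick. As an application, the symplectic homeomorphisms of such a domain form a group with the same weak homotopy type as the group of symplectomorphisms. In particular the $C^0$ symplectic mapping class group equals the smooth one.
\end{abstract}

\tableofcontents

\section{Introduction}

A Liouville domain is a compact manifold $W$ with a $1$-form $\lambda$ such that $\omega=d\lambda$ is symplectic and the Liouville field $Z$, defined by $Z\lrcorner\,\omega=\lambda$, points outwards along $\partial W$. It is a Weinstein domain if $Z$ is gradient-like for a Morse function that has $\partial W$ as a regular level. Stein domains, Milnor fibres and cotangent disk bundles all carry such a structure.

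We write $\Symp_c(W)$ for the group of symplectomorphisms supported in the interior of $W$, and $\Ham_c(W)$ for the subgroup of time-one maps of compactly supported Hamiltonian flows. For a Weinstein domain of dimension four we have $H^1_c(\intr W)\cong H_3(W)=0$, so $\Ham_c(W)$ is the identity component of $\Symp_c(W)$ in the $C^\infty$-topology. A Riemannian metric defines the right-invariant distance
\[
d_{C^0}(\phi,\psi):=\max_{x\in W}d(\phi(x),\psi(x)).
\]
The closure of $\Symp_c(W)$ in the homeomorphism group of $W$ is denoted by $\overline{\Symp}(W)$, and its elements are called symplectic homeomorphisms.

In the $C^\infty$-topology, symplectomorphism groups are locally contractible by Weinstein's neighborhood theorem. The homeomorphism group of a compact manifold is locally contractible by the work of \v{C}ernavski\u{\i} \cite{Ce} and Edwards--Kirby \cite{EK}. Neither argument applies to symplectomorphisms with the $C^0$-topology, and the following is a long-standing problem, see \cite[\S1]{AMW}.

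\begin{question}\label{q:lpc}
Is the group of compactly supported Hamiltonian diffeomorphisms of a symplectic manifold locally path connected in the $C^0$-topology?
\end{question}

\subsection{Main theorem}
The answer is positive for closed surfaces and for standard balls \cite{Fa,Sey}. Atallah, Mak and Wu \cite{AMW} list these as the only known cases. They prove that on certain rational surfaces a $C^0$-small symplectomorphism is Hamiltonian, with no bound on the size of the isotopy.

Entov, Polterovich and Py \cite{EPP} proposed attacking $C^0$ problems in dimension four with pseudo-holomorphic curves. Alizadeh \cite{Al} did this for $\mathbb D^2\times\mathbb D^2$. He cuts a $C^0$-small map along a hypersurface, pastes it to the identity, and fills the gap using Gromov's theory. The filling is confined to a prescribed region, but nothing is known about its size within that region. We use this idea to answer Question \ref{q:lpc} for all four-dimensional Weinstein domains.

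A \emph{family} on a symplectic manifold is a map $y\mapsto\phi_y$ from a finite simplicial complex $Y$ to its symplectomorphisms, which is continuous in the $C^\infty$-topology and has all supports in one compact subset of the interior. It is \emph{$\epsilon$-small} if $d_{C^0}(\phi_y,\id)<\epsilon$ for all $y$. A \emph{contraction} of it is a family $\phi_{y,s}$ over $Y\times[0,1]$ with $\phi_{y,0}=\id$ and $\phi_{y,1}=\phi_y$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $W$ be a Weinstein domain of dimension four. For every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-small family on $W$ has an $\epsilon$-small contraction. The number $\delta$ does not depend on the parameter space. In particular, $\Ham_c(W)$ and $\Symp_c(W)$ are locally path connected in the $C^0$-topology.
\end{theorem}

We do not answer Question \ref{q:lpc} for closed four-manifolds or in higher dimensions, see Remark \ref{rem:closed}.

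\subsection{Outline of the proof}
In \S\ref{sec:ext} we put the cut-and-paste argument of \cite{Al} in a local form with parameters: a family of symplectic embeddings defined near the boundary of a convex body in $\R^4$ extends over the body.

Suppose first that $W$ has no $2$-handles. The Liouville flow pushes the support of a family into a thin tube around a graph. As in \cite{Al}, we cut the tube into short pieces with the extension lemma. In each piece Gromov's theorem provides a contraction, which is small because the piece is small. This is \S\ref{sec:frag}.

On a $2$-handle the cuts would form a connected grid, and the lack of control would spread along it. In \S\ref{sec:torus} we use instead Kirby's torus trick \cite{Ki,EK} on the Lagrangian core of the handle. We pull the family back to the cotangent bundle of an immersed punctured torus. The extension lemma fills the puncture, and so takes the place of the Schoenflies theorem in Kirby's argument. Wendl's theorem on $T^*T^2$ lets us cut off the lift to $T^*\R^2$ far away, and we compress the result back into the handle. (A bi-Lipschitz torus trick, due to Sullivan, was recently applied to topological symplectic manifolds in \cite{CZ}.)

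The compression keeps the displacement along the core small, but it stretches the support in the normal directions by an amount that depends on the family. To undo this we must run the Liouville flow for an arbitrarily long time. In \S\ref{sec:slow} we modify the Liouville form so that its flow never separates nearby points by much. The pieces are assembled in \S\ref{sec:proof}.

\subsection{The group of symplectic homeomorphisms}
Jannaud \cite{Ja1,Ja2} studied the map $\pi_0\Symp_c(W)\to\pi_0\overline{\Symp}(W)$ from the smooth to the $C^0$ symplectic mapping class group. Using barcodes, he showed that certain subgroups generated by Dehn twists inject. Combining results in the literature, \cite{AMW} show that the identity component is $C^0$-closed for the $A_n$ Milnor fibres. Theorem \ref{thm:main} decides both injectivity and surjectivity, for all homotopy groups at once.

\begin{theorem}\label{thm:homeo}
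Let $W$ be a Weinstein domain of dimension four. The inclusion
\[
(\Symp_c(W),C^\infty)\longrightarrow(\overline{\Symp}(W),C^0)
\]
is a weak homotopy equivalence, and $\overline{\Symp}(W)$ is locally $k$-connected for every $k$.
\end{theorem}

\subsection{Applications}
In \S\ref{sec:app} we prove Theorem \ref{thm:homeo} and draw two consequences. The first answers, for Weinstein four-manifolds, the question of whether the identity component of the symplectomorphism group is $C^0$-closed \cite[Question 1.1]{AMW}.

\begin{corollary}\label{cor:closed}
The group $\Ham_c(W)$ is open and closed in $\Symp_c(W)$ for the $C^0$-topology. Its closure is the path component of the identity in $\overline{\Symp}(W)$.
\end{corollary}

\begin{corollary}\label{cor:examples}
If $W$ is a cotangent disk bundle of $S^2$ or $\R P^2$, then $\overline{\Symp}(W)$ is weakly equivalent to $\Z$. For $T^2$ it is weakly contractible. If $W$ is the four-dimensional $A_n$ Milnor fibre, it is weakly equivalent to the braid group on $n+1$ strands.
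\end{corollary}

\section{Theory of pseudo-holomorphic curves}
We use three published theorems. Each is proved with foliations by holomorphic curves.

\begin{theorem}[Gromov, McDuff; {\cite[Theorem 9.4.2]{MS}}]\label{thm:GM}
Let $X$ be a connected symplectic $4$-manifold with no symplectically embedded sphere of self-intersection $-1$. Let $K\subset X$ be compact, let $V\subset\R^4$ be compact and star-shaped, and let $\iota:\R^4\setminus V\to X\setminus K$ be a symplectomorphism. For every neighborhood $U$ of $K$ there is a symplectomorphism $X\to\R^4$ equal to $\iota^{-1}$ outside $U$.
\end{theorem}

\begin{theorem}[Gromov \cite{Gr}; {\cite[Theorem 9.5.2]{MS}}]\label{thm:G}
Every family on a convex open subset $V\subset\R^4$ has a contraction on $V$.
\end{theorem}

\begin{theorem}[Wendl \cite{Wen}]\label{thm:W}
The group of compactly supported symplectomorphisms of $T^*T^2$ is weakly contractible. That is, every family on $T^*T^2$ has a contraction.
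\end{theorem}

By the usual smoothing in Weinstein charts, a contraction can be taken smooth in the variable $s$.

\section{Symplectic extension in dimension four}\label{sec:ext}

Families of embeddings are also understood to be $C^\infty$-continuous over a finite complex.

\begin{lemma}[Extension lemma]\label{lem:ext}
Let $V\subset\R^4$ be a compact convex set with non-empty interior. Let $f_y$ be a family of symplectic embeddings of a neighborhood of $\partial V$ into $\R^4$. There is a family of symplectic embeddings $g_y:V\to\R^4$ that agree with $f_y$ on a fixed neighborhood of $\partial V$ in $V$.
\end{lemma}

The image of any extension is the compact region bounded by $f_y(\partial V)$. In particular it lies in the convex hull of $f_y(\partial V)$.

\begin{proof}
We first treat a single embedding $f$. Choose a convex body $V'\subset\intr V$ with smooth boundary such that $f$ is defined near $V\setminus\intr V'$. The sphere $f(\partial V')$ bounds a compact domain $K$. Let $\lambda_0$ be a primitive of the standard form $\omega_0$. Since $f^*\lambda_0-\lambda_0$ is exact near $\partial V'$,
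\[
\int_{\partial V'}f^*(\lambda_0\wedge\omega_0)=\int_{V'}\omega_0^2>0 .
\]
By Stokes' theorem, $f$ carries the boundary orientation of $\partial V'$ to that of $\partial K$. Hence it maps the inner side of $\partial V'$ into $K$, and
\[
X:=K\cup_f(\R^4\setminus\intr V')
\]
is a symplectic manifold. Its form is exact by Mayer--Vietoris, because $H^1(S^3)=0$, so $X$ contains no symplectic sphere. Theorem \ref{thm:GM} gives a symplectomorphism $\R^4\to X$ which is the tautological map outside a compact subset of $\intr V$. It sends $V$ onto $K\cup(V\setminus V')$. This set embeds in $\R^4$ by the inclusion on $K$ and by $f$ on $V\setminus V'$, and the composition is the desired extension.

Next we show that extensions can be chosen continuously near any parameter $y_0$. Let $g$ extend $f_{y_0}$, and prolong it by $f_{y_0}$ to a neighborhood of $V$. For $y$ near $y_0$, the map $g^{-1}f_y$ is $C^1$-close to the identity on a thin shell around $\partial V$. The shell is simply connected, so this map has a $C^2$-small generating function depending continuously on $y$. Cutting off the function gives symplectomorphisms $k_y$ supported in the shell and equal to $g^{-1}f_y$ near $\partial V$. Then $gk_y$ extends $f_y$.

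Finally, subdivide $Y$ so that a continuous choice $g^\sigma_y$ exists over each closed simplex $\sigma$, and construct $g_y$ by induction on skeleta. If $g_y$ is defined over $\partial\sigma$, then $(g_y^\sigma)^{-1}g_y$ is a family on $\intr V$ over $\partial\sigma$. By Theorem \ref{thm:G} it extends over $\sigma$, and hence so does $g_y$.
\end{proof}

\section{Fragmentation in the subcritical case}\label{sec:frag}

A Liouville manifold $(X,\lambda)$ is the completion of a Liouville domain. We write $\Lambda_t$ for the flow of $-Z$, so that $\Lambda_t^*\omega=e^{-t}\omega$. Conjugation by $\Lambda_t$ takes families to families. The skeleton $\Sk(X)$ is the set of points whose forward $Z$-trajectory is bounded. If $K$ is a Liouville domain with completion $X$, the compact sets $\Lambda_t(K)$ are neighborhoods of $\Sk(X)$ which decrease to it as $t\to\infty$.

\begin{definition}\label{def:LC}
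A symplectic manifold $X$ has property \emph{(LC)} if for every compact $K\subset X$ there is a compact $K'\subset X$ for which the following holds. For every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-small family supported in $K$ has an $\epsilon$-small contraction supported in $K'$.
\end{definition}

This property does not depend on the metric, and it is invariant under symplectomorphisms.

The next lemma is the fragmentation lemma of \cite{Al} with parameters. Let $U$ be a compact surface with an area form and let $D\subset\C$ be an open disk. Let $R_1,\dots,R_m\subset U$ be disjoint rectangles with area-preserving coordinates $(q,p)\in[-3\ell,3\ell]\times[-h,h]$, whose sides $p=\pm h$ lie on $\partial U$.

\begin{lemma}[Fragmentation lemma]\label{lem:frag}
There is $\delta>0$ such that every $\delta$-small family on $\intr U\times D$ factors as $\phi_y=\psi_y\theta_y$. Here $\psi_y$ is a family on $\bigcup_j\intr R_j\times D$, and $\theta_y$ is the identity on the part $\{|q|\le\ell\}$ of each $R_j\times D$.
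\end{lemma}

\begin{proof}
Choose $\delta$ so that a $\delta$-small map sends the part $\{|q|\le2\ell\}$ of $R_j\times D$ into $R_j\times D$ and changes $q$ there by less than $\ell/2$. We work in the coordinates of one $R_j\times\overline D\subset\R^4$. Call \emph{lateral} the faces where $|p|=h$ or the second component lies in $\partial D$. The $\phi_y$ are the identity near these faces, uniformly in $y$, and we extend them by the identity across these faces. Put
\[
V_\pm:=\{\ell\le\pm q\le2\ell\}\times[-h,h]\times\overline D .
\]
Define $f_y$ to be $\phi_y$ near the face $\pm q=\ell$ of $V_\pm$, and the identity near the other faces. It is injective on a thin neighborhood of $\partial V_\pm$. Indeed, suppose $x$ is near the first face and $\phi_y(x)$ is near one of the others. Then $\phi_y(x)$ is near a lateral face, so it is fixed by $\phi_y$ and equals $x$.

Extend $f_y$ over $V_\pm$ by Lemma \ref{lem:ext}. Define $\psi_{y,j}$ to be $\phi_y$ on $\{|q|\le\ell\}$, these extensions on $V_\pm$, and the identity elsewhere. This is a local symplectomorphism of $\R^4$ equal to the identity outside a compact subset of $\intr R_j\times D$. It is therefore a covering map, and hence a symplectomorphism. Set $\psi_y=\prod_j\psi_{y,j}$ and $\theta_y=\psi_y^{-1}\phi_y$.
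\end{proof}

Let $\hat F$ be the completion of a disk with radial Liouville field and finitely many standard $1$-handles attached. Its skeleton $\Gamma$ is a bouquet of circles, or a point. We give $\hat F\times\C$ the product Liouville form, with field $\frac12w\partial_w$ on the factor $\C$. The skeleton of the product is $\Gamma\times\{0\}$.

\begin{proposition}\label{prop:sub}
The manifold $\hat F\times\C$ has property (LC).
\end{proposition}

\begin{proof}
We may assume that $K$ is a Liouville domain with completion $\hat F\times\C$, and we take $K'=K$. Fix $\epsilon>0$. Choose finitely many smooth points of $\Gamma$ that cut it into small trees. Near each of them choose Darboux coordinates in which $\Gamma$ is the $q$-axis.

Now take a thin regular neighborhood $U$ of $\Gamma$, rectangles $R_j$ centered at these points, and a small disk $D$ around $0$, such that $U\times\overline D\subset K$. The arcs $q=0$ cut $\intr U$ into open disks $U_i$, and we can arrange that all the sets $R_j\times D$ and $U_i\times D$ have diameter less than $\epsilon/2$. Each $U_i$ is symplectomorphic to a round disk, so Theorem \ref{thm:G} applies to $U_i\times D$.

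Fix $T$ with $\Lambda_T(K)\subset\intr U\times D$. Let $\phi_y$ be a $\delta$-small family supported in $K$. If $\delta$ is small enough, the conjugates $\Lambda_t\phi_y\Lambda_t^{-1}$, $0\le t\le T$, are $\epsilon$-small, and the last of them factors as $\psi_y\theta_y$ by Lemma \ref{lem:frag}. The family $\theta_y$ is a product of families on the disjoint sets $U_i\times D$. By Theorem \ref{thm:G} we can contract $\psi_y$ inside the sets $\intr R_j\times D$, and $\theta_y$ inside the sets $U_i\times D$. Both contractions are $\epsilon/2$-small, so their product is $\epsilon$-small.
\end{proof}

\section{The torus trick on a Lagrangian handle}\label{sec:torus}

In this section $(q,p)$ are the coordinates of $T^*\R^2$. The \emph{base displacement} of a map $\phi$ is $\sup|q\circ\phi-q|$. For a local diffeomorphism $\alpha$ we write $\alpha_*$ for its cotangent lift.

\begin{lemma}[Handle lemma]\label{lem:handle}
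For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $\phi_y:\{|q|\le3\}\to T^*\R^2$ be a family of symplectic embeddings of base displacement less than $\delta$, all equal to the inclusion outside one compact set. Then there is a family $\psi_{y,s}$ on $\{|q|<3\}$, $s\in[0,1]$, of base displacement less than $\epsilon$, such that
\[
\psi_{y,0}=\id,\qquad \psi_{y,1}=\phi_y\ \text{ on }\{|q|\le1\}.
\]
\end{lemma}

No bound is claimed for $|p|$ on the support of $\psi_{y,s}$.

\begin{proof}
We may assume $\epsilon<1$. Put $\rho=\epsilon/6$. We write $D(a,r)$ for the open disk of center $a$ and radius $r$.

\emph{Step 1: pulling back.} Let $\mathbb T=\R^2/(10\Z)^2$ and $o=(5,5)$. There is an immersion $\alpha:\mathbb T\setminus\{o\}\to D(0,3)$ which is the identity on the disk $\{|q|\le2\}$. To obtain it, take any orientation preserving immersion of the punctured torus in the plane, and compose it on the right and on the left with suitable embeddings.

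Let $A=\mathbb T\setminus D(o,\rho)$. Choose $\kappa<\rho/2$ so that $\alpha$ is injective on $D(a,2\kappa)$ for all $a\in A$. Then choose $\delta<\kappa$ so that $\alpha(D(a,\kappa))\supset D(\alpha(a),\delta)$ for all $a\in A$. For $x\in T^*_a\mathbb T$ with $a\in A$, let $\hat\phi_y(x)$ be the unique point over $D(a,\kappa)$ satisfying
\[
\alpha_*\hat\phi_y(x)=\phi_y(\alpha_*x).
\]
The map $\hat\phi_y$ is a symplectic immersion. It is the identity for $|p|\ge L-1$, for some $L$ independent of $y$, and it equals $\phi_y$ over $\{|q|\le1\}$. It is also injective. If $\hat\phi_y(x)=\hat\phi_y(x')$, then $\alpha_*x=\alpha_*x'$ and the two base points are less than $2\kappa$ apart, so $x=x'$.

\emph{Step 2: filling the puncture.} In the flat chart around $o$ consider the convex set $V=\overline{D(o,2\rho)}\times\{|p|\le L\}$. Take $\hat\phi_y$ near the part of $\partial V$ over $\partial D(o,2\rho)$, and the identity near the part $|p|=L$. As in Lemma \ref{lem:frag}, this is an embedding of a neighborhood of $\partial V$. Extend it over $V$ by Lemma \ref{lem:ext}. The image of the extension lies over $D(o,3\rho)$.

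Redefine $\hat\phi_y$ over $D(o,2\rho)$ to be this extension on $V$ and the identity outside $V$. We get a local symplectomorphism of $T^*\mathbb T$ equal to the identity outside a compact set. It is a covering of degree one, hence a symplectomorphism. It moves base points by at most $5\rho$. Let $\tilde\phi_y$ be its lift to $T^*\R^2$ which is the identity for large $|p|$. This lift has base displacement at most $5\rho$, and it equals $\phi_y$ on $\{|q|\le1\}$.

\emph{Step 3: cutting off and compressing.} By Theorem \ref{thm:W}, the family $\hat\phi_y$ has a contraction. Since $H^1_c(T^*\mathbb T)=0$, the contraction is generated by Hamiltonians $H_{y,s}$ supported in one compact set. Their lifts $\tilde H_{y,s}$ to $T^*\R^2$ generate $\tilde\phi_y$. Let $c=\sup|\partial_p\tilde H_{y,s}|$, which is finite by periodicity.

Fix a $1$-Lipschitz radial diffeomorphism $\sigma:\R^2\to D(0,3)$ which is the identity on $\{|q|\le2\}$ and satisfies $\|d\sigma_q\|\to0$ as $|q|\to\infty$. Choose $R\ge2$ such that $c\|d\sigma_q\|\le5\rho$ for $|q|\ge R$. Let $\chi:\R^2\to[0,1]$ be compactly supported and equal to $1$ on $D(0,R+2c+1)$. Let $\psi'_y$ be the time-one map of $\chi(q)\tilde H_{y,s}$.

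The cutoff depends only on $q$, so $|\dot q|\le c$ along every trajectory of this Hamiltonian. Therefore $\psi'_y=\tilde\phi_y$ on $\{|q|\le R+c\}$. A trajectory starting in $\{|q|\ge R+c\}$ projects to a path of length at most $c$ outside $D(0,R)$, and the image of this path under $\sigma$ has length at most $5\rho$. It follows that
\[
\psi_y:=\sigma_*\psi'_y\sigma_*^{-1}
\]
is a family on $\{|q|<3\}$ of base displacement at most $5\rho<\epsilon$. It equals $\phi_y$ on $\{|q|\le1\}$.

\emph{Step 4: contracting.} Conjugate $\psi_y$ by the conformally symplectic maps $(q,p)\mapsto(sq,p)$, with $s$ decreasing from $1$ to $\rho$. This does not increase the base displacement, and it ends with a family on the convex set $\{|q|<\epsilon/2\}$. Contract that family inside this set by Theorem \ref{thm:G}. The concatenation is the required $\psi_{y,s}$.
\end{proof}

\section{Slow Liouville flows}\label{sec:slow}

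Suppose that a Liouville manifold $X$ of dimension $2n$ is obtained from a Liouville domain $X_-$ by attaching standard Weinstein handles of index $n$ and completing \cite{Wei}. We use only the following features of this construction.
\begin{itemize}
\item[(H1)] There are disjoint Darboux boxes $B_i=\{|q|\le4,\ |p|\le b\}\subset\R^n\times\R^n$ in $X\setminus X_-$, one for each handle, in which $\omega=dp\wedge dq$ and $Z=2p\,\partial_p-q\,\partial_q$.
\item[(H2)] A forward trajectory that leaves a box goes to infinity and never meets a box again. In particular $\Sk(X)\cap B_i=\{p=0\}$.
\item[(H3)] The skeleton of $X$ is the union of $\Sk(X_-)$ and the stable manifolds of the centers of the boxes. Every non-constant trajectory in these stable manifolds comes from $X_-$.
\end{itemize}
These properties persist if we add to $\lambda$ the differential of a function supported in $\intr X_-$. Such a change does not affect the part of the skeleton outside $X_-$. We identify the completion $\hat X_-$ with the open subset of $X$ swept out by the forward flow of $X_-$.

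Homotopic Weinstein structures have symplectomorphic completions \cite[Proposition 11.8]{CE}. The handle decomposition of Weinstein domains therefore gives the following, see \cite{CE} or \cite{GP}.

\begin{theorem}\label{thm:model}
The completion of a connected Weinstein domain of dimension four is symplectomorphic to a Liouville manifold $X$ obtained by attaching $2$-handles to a domain $X_-$ with $\hat X_-=\hat F\times\C$, where $\hat F$ is as in \S\ref{sec:frag}.
\end{theorem}

\begin{definition}
Fix a metric. A Liouville form is \emph{$\eta$-slow} if its skeleton has a neighborhood such that every backward trajectory starting there has diameter less than $\eta$.
\end{definition}

We obtain slow forms by making the Liouville field vanish on most of the core of each handle. Morse--Bott handles of this kind appear in the work of Starkston \cite{St}.

\begin{lemma}\label{lem:slow}
Let $X$ be obtained from $X_-$ as above, and suppose that $\lambda|_{X_-}$ is $\eta$-slow. There is a function $f$, supported in any prescribed neighborhood of $\Sk(X)$, such that:
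\begin{enumerate}
\item $\lambda+df$ has the same skeleton as $\lambda$;
\item $\lambda+df$ is $4\eta$-slow;
\item for some $r_0>0$, its Liouville field is $p\,\partial_p$ on the part $\{|p|\le r_0\}$ of every $B_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_-$ be an open neighborhood of $\Sk(X_-)$, invariant under the backward flow, in which backward trajectories have diameter less than $\eta$.

For $R\ge4$ put $t=\log((R+2)/4)$ and $r=e^{-2t}b$. Compose the map $(q,p)\mapsto(e^{-t}q,e^{2t}p)$ with the coordinates of $B_i$ and with $\Lambda_t$. This gives Darboux coordinates $\{|q|\le R+2,\ |p|\le r\}$ on $\Lambda_t(B_i)$, in which again $Z=2p\,\partial_p-q\,\partial_q$. They agree with the original ones where $|q|\le4$. Take $R$ so large that the sets $\Lambda_t(B_i)$ lie in the prescribed neighborhood, and that each stable manifold lies in $N_-$ outside its disk $\{|q|<R\}$. The latter is possible by (H3).

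Put $P_i=\{|q|\le R+1,\ |p|\le r\}$. Let $\chi$ be a non-decreasing function equal to $0$ on $[0,R]$ and to $1$ near $[R+1,\infty)$. Let $\beta:[0,\infty)\to[0,1]$ equal $1$ near $0$ and $0$ near $[r,\infty)$. Define
\[
f:=-\beta(|p|)\,\bigl(1-\chi(|q|)\bigr)\,\langle p,q\rangle\quad\text{on each }P_i,
\]
and $f=0$ elsewhere. Let $Z'$ be the Liouville field of $\lambda+df$. Where $\beta=1$, it is given by
\begin{equation}\label{eq:field}
\dot q=-\chi q,\qquad \dot p=(1+\chi)p+\chi'\,\frac{\langle p,q\rangle}{|q|}\,q .
\end{equation}
This proves (3). The derivative of $\beta$ contributes only to $\dot q$. So on all of $P_i$ the component $\dot p$ is a convex combination of $2p$ and the expression in \eqref{eq:field}, and
\[
Z'|p|^2\ge2|p|^2 .
\]

The field $Z'$ is tangent to $\{p=0\}$, so the old skeleton is invariant under its flow. Consider a forward $Z'$-trajectory outside the old skeleton. If it meets no $P_i$, it is a $Z$-trajectory and is unbounded. If it meets $P_i$, it has $p\ne0$ there and leaves through the face $|p|=r$. From then on it is an unbounded $Z$-trajectory, by (H2). This proves (1).

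For (2), choose $r_0<r$ so small that $\beta=1$ on $[0,r_0]$, that every fibre $\{q\}\times\{|p|\le r_0\}$ of $P_i$ has diameter less than $\eta$, and that $\{R\le|q|\le R+1,\ |p|\le r_0\}\subset N_-$. Then
\[
O:=\Bigl(N_-\setminus\bigcup_iP_i\Bigr)\cup\bigcup_i\bigl(P_i\cap\{|p|<r_0\}\bigr)
\]
is a neighborhood of the skeleton. By (1) it contains a smaller neighborhood $N$ which is invariant under the backward flow of $Z'$.

A backward trajectory in $N$ cannot enter any $P_i$ from outside. Indeed, the face $|p|=r$ is disjoint from $O$, and the backward flow points outwards along the face $|q|=R+1$. So a backward trajectory that starts in $N\setminus\bigcup P_i$ is a $Z$-trajectory in $N_-$, and it has diameter less than $\eta$.

Suppose instead that it starts in $P_i$. By \eqref{eq:field}, $|p|$ does not increase and $q$ moves outwards along its ray. If $|q|\le R$, the trajectory stays in one fibre. Otherwise the point $(q,0)$ moves along a backward $Z$-trajectory in $N_-$, so the portion inside $P_i$ has diameter less than $3\eta$. The rest of the trajectory, if there is any, is a $Z$-trajectory in $N_-$. In all cases the diameter is less than $4\eta$.
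\end{proof}

\begin{proposition}\label{prop:slow}
Let $(X,\lambda)$ be as in Theorem \ref{thm:model}. Let $K$ be a Liouville domain with completion $X$ that contains $X_-$ and the boxes in its interior. For every $\eta>0$ there is an $\eta$-slow form $\lambda'=\lambda+df$, with $f$ supported in $\intr K$, such that:
\begin{enumerate}
\item the skeleton of $\lambda'$ agrees with that of $\lambda$ outside $X_-$;
\item for some $r_0>0$, the Liouville field of $\lambda'$ is $p\,\partial_p$ on the part $\{|p|\le r_0\}$ of every $B_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The radial form on the disk is $\eta$-slow for every $\eta$. Lemma \ref{lem:slow} with $n=1$ therefore gives a function $f_0$ on $\hat F$, supported as close to $\Gamma$ as we like, which makes the form on $\hat F$ as slow as we like.

On $\hat F\times\C$ add the differential of $\beta(|w|)f_0$, where $\beta$ equals $1$ near $0$ and has small support. We can arrange that this function is supported in $\intr X_-$. The new Liouville field still satisfies $Z|w|^2=|w|^2$, because the Hamiltonian field of $\beta(|w|)$ preserves $|w|$. Near $w=0$ it is a product field. Hence its skeleton is $\Gamma\times\{0\}$, and for a suitable $f_0$ the form on $X_-$ is $\eta/4$-slow. Now apply Lemma \ref{lem:slow} with $n=2$.
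\end{proof}

\section{Contraction of small families}\label{sec:proof}

\begin{theorem}\label{thm:LC}
The manifold $X$ of Theorem \ref{thm:model} has property (LC).
\end{theorem}

\begin{proof}
Use a metric on $X$ that is Euclidean on the boxes. We may assume that the compact set $K$ is a Liouville domain as in Proposition \ref{prop:slow}. Let
\[
C:=X_-\cup\Bigl(\Sk(X)\setminus\bigcup_i\bigl(B_i\cap\{|q|<1\}\bigr)\Bigr).
\]
By (H3) this is a compact subset of $\hat X_-=\hat F\times\C$. Let $K_1$ be a compact neighborhood of $C$ in $\hat X_-$, and let $K_1'$ be given for $K_1$ by Proposition \ref{prop:sub}. We take $K'=K\cup K_1'$.

\emph{Choice of constants.} Fix $\epsilon>0$. Let $\delta_1<\epsilon$ be given by Proposition \ref{prop:sub} for $K_1$ and $\epsilon$. Let $\delta_2$ be given by Lemma \ref{lem:handle} for $\delta_1/4$. Choose $\eta$ with
\[
3\eta<\min\{\delta_1/2,\ \delta_2,\ 1,\ b/2\}.
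\]
Let $\lambda'$ and $r_0\le b/2$ be given by Proposition \ref{prop:slow}. From now on $\Lambda_t$ is the backward flow of $\lambda'$.

Choose $T$ so large that backward trajectories starting in $\Lambda_T(K)$ have diameter less than $\eta$, and that
\begin{equation}\label{eq:thin}
\Lambda_T(K)\cap B_i\subset\{|p|<r_0\}\quad\text{for all }i .
\end{equation}
Finally choose $\delta$ so that $d(\Lambda_tx,\Lambda_tx')<\eta$ whenever $x,x'\in K$, $d(x,x')<\delta$ and $0\le t\le T$. By the choice of $T$, such points satisfy $d(\Lambda_tx,\Lambda_tx')<3\eta$ for all $t\ge0$.

\emph{Flowing.} Let $\phi_y$ be a $\delta$-small family supported in $K$. For every $t\ge0$ the family
\[
\phi^t_y:=\Lambda_t\phi_y\Lambda_t^{-1}
\]
is $3\eta$-small and supported in $\Lambda_t(K)\subset K$.

\emph{Clearing the handles.} By \eqref{eq:thin}, $\phi_y^T$ maps $B_i\cap\{|q|\le3\}$ into $B_i$, and it is the identity there when $|p|\ge r_0$. Extending it by the identity for $|p|>b$, we get a family of embeddings of $\{|q|\le3\}\subset T^*\R^2$ with base displacement less than $\delta_2$. Let $\psi_{y,s}$ be given for it by Lemma \ref{lem:handle}, and let $\psi^t_{y,s}$ be its conjugate by $(q,p)\mapsto(q,e^{-t}p)$.

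The conjugation does not change the base displacement. As $t\to\infty$, the supports of $\psi^t_{y,s}$ shrink to a subset of $\{|q|\le3,\ p=0\}$, uniformly in $y$ and $s$. So for large $t$ we may regard $\psi^t_{y,s}$ as a $\delta_1/2$-small family on $B_i$. We keep the notation $\psi^t_{y,s}$ for the product of these families over all $i$.

We claim that
\begin{equation}\label{eq:agree}
\psi^t_{y,1}=\phi_y^{T+t}\quad\text{on }B_i\cap\{|q|\le1\}.
\end{equation}
On the part $\{|p|\le r_0\}$ of $B_i$ the flow is $\Lambda_t(q,p)=(q,e^{-t}p)$. This gives \eqref{eq:agree} at points with $|p|\le e^{-t}r_0$. Now let $x$ be a point of $B_i\cap\{|q|\le1\}$ with $|p|>e^{-t}r_0$. It is fixed by $\psi^t_{y,1}$. If $x$ belonged to $\Lambda_{T+t}(K)$, its forward trajectory would stay in $\Lambda_T(K)$ up to time $t$. By that time it has reached $|p|\ge r_0$ in $B_i$, contradicting \eqref{eq:thin}. So $x$ is fixed by $\phi_y^{T+t}$ as well, and the claim follows.

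\emph{Conclusion.} The families $(\psi^t_{y,s})^{-1}\phi_y^{T+t}$, $s\in[0,1]$, are $\delta_1$-small. They join $\phi_y^{T+t}$ to
\[
\theta_y:=(\psi^t_{y,1})^{-1}\phi_y^{T+t}.
\]
For large $t$ the support of $\theta_y$ lies in an arbitrarily small neighborhood of the skeleton of $\lambda'$. By \eqref{eq:agree} it avoids the interior of each $B_i\cap\{|q|\le1\}$. By Proposition \ref{prop:slow}(1), it therefore lies in $K_1$ once $t$ is large. Fix such a $t$, which may depend on the family. By the choice of $\delta_1$, the family $\theta_y$ has an $\epsilon$-small contraction supported in $K_1'$.

The three homotopies, from $\phi_y$ to $\phi_y^{T+t}$, from there to $\theta_y$, and from there to the identity, are $\epsilon$-small and supported in $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $W$ is connected. By Theorems \ref{thm:model} and \ref{thm:LC}, its completion has property (LC). Let $K'$ be given for $K=W$. Let $\Lambda_t$ now be the backward Liouville flow of $W$, and fix $T$ with $\Lambda_T(K')\subset\intr W$.

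Given a $\delta$-small family on $W$, first conjugate it by $\Lambda_t$ for $0\le t\le T$. Then follow the conjugate by $\Lambda_T$ of the contraction provided by (LC). Both homotopies are supported in $\intr W$. Since $T$ is fixed, they are $\epsilon$-small when $\delta$ is small enough. None of the choices of $\delta$ above involved $Y$.

Taking $Y$ to be a point, and using the right-invariance of $d_{C^0}$, gives local path connectedness. A path of symplectomorphisms starting at the identity lies in $\Ham_c(W)$, so this holds for both groups.
\end{proof}

\begin{remark}\label{rem:closed}
The time $t$ in the proof of Theorem \ref{thm:LC} depends on the constant $c$ in Lemma \ref{lem:handle}, for which we have no bound in terms of $\delta$. The Liouville flow is thus essential, and the argument does not apply to closed manifolds.
\end{remark}

\section{Applications}\label{sec:app}

Throughout this section $G=\Symp_c(W)$ and $\overline G=\overline{\Symp}(W)$. The $C^\infty$-topology on $G$ is the direct limit topology over compact supports, so continuous maps from finite complexes to $G$ are the same as families. We write $\delta(\epsilon)\le\epsilon$ for the number in Theorem \ref{thm:main}, and we choose it non-decreasing in $\epsilon$.

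\subsection{The homotopy type of the group of symplectic homeomorphisms}

\begin{lemma}\label{lem:approx}
Let $(Y,Y_0)$ be a finite simplicial pair, and let $h:Y\to\overline G$ be a continuous map whose restriction to $Y_0$ is a family. For every $\epsilon>0$ there is a family $g$ over $Y$ that equals $h$ on $Y_0$ and satisfies $d_{C^0}(g_y,h_y)<\epsilon$ for all $y$.
\end{lemma}

\begin{proof}
Let $m=\dim Y$. Put $\epsilon_m=\epsilon$ and $\epsilon_{j-1}=\frac13\delta(\epsilon_j/3)$. Subdivide $Y$ so that $h$ varies by less than $\epsilon_0$ on each simplex. Set $g=h$ on $Y_0$, and at each other vertex $v$ choose $g_v\in G$ within $\epsilon_0$ of $h_v$.

Suppose that $g$ is defined on the $(j-1)$-skeleton and is within $\epsilon_{j-1}$ of $h$ there. Let $\sigma$ be a $j$-simplex not in $Y_0$, and let $v$ be one of its vertices. The family $g_yg_v^{-1}$ over $\partial\sigma$ is $3\epsilon_{j-1}$-small. By Theorem \ref{thm:main} it extends to an $\epsilon_j/3$-small family $k_y$ over $\sigma$. Put $g_y=k_yg_v$. Then $d_{C^0}(g_y,h_y)<\epsilon_j/3+2\epsilon_0<\epsilon_j$.
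\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homeo}]
Let $Y$ be a finite complex. If two families over $Y$ are homotopic in $\overline G$, they are homotopic in $G$, by Lemma \ref{lem:approx} applied to the pair $(Y\times[0,1],Y\times\{0,1\})$.

Conversely, let $h:Y\to\overline G$ be continuous and let $\epsilon>0$. For $n\ge0$ choose a family $g^{(n)}$ within $\frac12\delta(2^{-n}\epsilon)$ of $h$. The family $g^{(n+1)}_y(g^{(n)}_y)^{-1}$ is $\delta(2^{-n}\epsilon)$-small. Hence $g^{(n)}$ is homotopic to $g^{(n+1)}$ through families within $2^{-n}\epsilon$ of $g^{(n)}$. Run this homotopy on the interval $[1-2^{-n},1-2^{-n-1}]$. The concatenation converges uniformly to $h$. So it defines a homotopy in $\overline G$ from $g^{(0)}$ to $h$, which stays within $2\epsilon$ of $h$.

Thus the inclusion induces a bijection on free homotopy classes of maps from every finite complex. Since $G\to\overline G$ is a homomorphism, it is a weak homotopy equivalence.

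Finally, let $h:Y\to\overline G$ take values within $\frac12\delta(\epsilon)$ of the identity. By the previous paragraph an arbitrarily small homotopy takes $h$ to a $\delta(\epsilon)$-small family, and this family has an $\epsilon$-small contraction. Taking $Y$ to be a sphere and using right-invariance shows that $\overline G$ is locally $k$-connected for every $k$.
\end{proof}

\subsection{Symplectic mapping class groups in the \texorpdfstring{$C^0$}{C0}-topology}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
By Theorem \ref{thm:main}, the subgroup $\Ham_c(W)$ contains a $C^0$-neighborhood of the identity in $G$. It is therefore open, and hence closed. By Theorem \ref{thm:homeo}, the path component $\overline G_0$ of the identity is open and closed in $\overline G$, and $\overline G_0\cap G=\Ham_c(W)$. Since $G$ is dense in $\overline G$, the closure of $\Ham_c(W)$ is $\overline G_0$.
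\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The Liouville flow shows that $\Symp_c(W)$ is weakly equivalent to the compactly supported symplectomorphism group of the completion. This group is weakly equivalent to $\Z$ for $T^*S^2$ by Seidel \cite{Se}, and for $T^*\R P^2$ by Evans \cite{Ev}. It is weakly contractible for $T^*T^2$ by Theorem \ref{thm:W}. For the $A_n$ Milnor fibre it is weakly equivalent to the braid group on $n+1$ strands, by Evans \cite{Ev} and Wu \cite{Wu}. Now apply Theorem \ref{thm:homeo}.
\end{proof}

\end{document}
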